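\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\frX}{{\mathfrak X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spf}{Spf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The genus of the Severi curve of a general K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The curves of geometric genus one in the primitive linear system of a general
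K3 surface are parametrized by a projective curve, the Severi curve. Chen,
Greer and Yang asked for the growth of its geometric and arithmetic genus and
whether it is irreducible, and they proved a lower bound for the geometric
genus. We determine both genera exactly, for K3 surfaces of every degree, in
terms of quasimodular forms. The main step is to show that each of the genus
one curves has at most one singular branch, which is then an ordinary cusp. We
prove this by writing down their parametrizations near an elliptic K3 surface.
The same description shows that the Severi curve is irreducible.
\end{abstract}

\maketitle

Let $(X,L)$ be a general primitively polarized complex K3 surface of genus
$p\ge 2$, so that $L^2=2p-2$ and $|L|\cong\PP^p$. The curves of geometric genus
one in $|L|$ move in a one-dimensional family. Its closure $V\subset|L|$, with
the reduced structure, is called the \emph{Severi curve} of $X$. The degree
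$e_p$ of $V$ and the number $N_p$ of rational curves in $|L|$ are given by the
formulas of Yau--Zaslow and G\"ottsche, as proved by Bryan and Leung \cite{BL}:
\begin{equation}\label{gyz}
  \sum_{p\ge0}N_p\,q^p=\prod_{i>0}\frac1{(1-q^i)^{24}},\qquad
  \sum_{p\ge1}e_p\,q^p=\sum_{n>0}n\,\sigma(n)\,q^n\cdot
  \prod_{i>0}\frac1{(1-q^i)^{24}},
\end{equation}
where $\sigma(n)$ is the sum of the divisors of $n$. In this paper we compute
the genus of $V$.

For $p=2$ the curve $V$ is the dual of a plane sextic, and for $p=3$ it is the
classical curve of bitangent planes of a quartic surface. For arbitrary $p$,
N.~Chen, Greer and Yang \cite{CGY} asked how the geometric and arithmetic genus
of $V$ grow, and whether $V$ is irreducible. By specializing to hyperelliptic K3
surfaces they bounded the sum of the geometric genera of the components of $V$
from below by a function of the order $e^{C\sqrt p}$, for some $C>0$. As they
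point out, this leaves open the possibility of many components of small genus.
Bruno and Lelli-Chiesa \cite{BLC} proved that $V$ is connected. Their
irreducibility theorem applies to curves of geometric genus at least $4$.

We work with the space $M$ of stable maps of genus one to $X$ with irreducible
source. If $M$ is smooth then it is the normalization of $V$, and its genus
follows from a Chern class computation of the kind carried out for plane curves
by Diaz and Harris \cite{DH2} and by Pandharipande \cite{P}: one counts the
zeros of the derivative of the universal map, and removes those that come from
the boundary. The difficulty is that $M$ is singular at every curve with two
cusps. A naive dimension count predicts that such curves do not occur on a
general K3 surface, but deformation theory alone does not exclude them.

To exclude them we specialize $X$ to an elliptic K3 surface with a section, as
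in the work of Bryan and Leung \cite{BL} and of X.~Chen \cite{C1,C2}. The limit
curves are in general highly non-reduced. Instead of resolving them, we pass to
the infinite cyclic cover of a neighborhood of a nodal fiber. There the
fibration survives the deformation, and the deck transformation acts on its base
by a translation. This lets us read off the parametrization of each curve from
a few Newton polygons.

We find that $M$ is smooth and irreducible, and that the geometric genus $g_p$
of $V$ is given by
\[ \sum_{p\ge1}(g_p-1)\,q^p=\sum_{n>0}(12n-13)\,\sigma(n)\,q^n\cdot
   \prod_{i>0}\frac1{(1-q^i)^{24}}, \]
where we put $g_1=0$. Exactly $k_p=24e_p-pN_p$ of the genus one curves in $|L|$
have a cusp, and the arithmetic genus of $V$ is $a_p=g_p+k_p+(p-1)N_p$. In
particular
\[ g_p\sim\frac{e^{4\pi\sqrt p}}{2\sqrt2\,\pi\,p^{21/4}}
   \qquad\text{and}\qquad a_p\sim 3g_p . \]

Section \ref{sec-maps} collects the deformation theory of $M$. In section
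\ref{sec-fiber} we construct coordinates near a nodal fiber. We use them to
prove the smoothness of $M$ in section \ref{sec-ram}, and its irreducibility in
section \ref{sec-comp}. The formulas are derived in section \ref{sec-genus}; see
theorem \ref{main}.


\section{Stable maps of genus one}\label{sec-maps}

As $(X,L)$ is general, all curves in $|L|$ are integral. By X.~Chen's theorem
\cite{C1} all rational curves in $|L|$ are nodal. By \cite{C2} the general
member of every component of $V$ is nodal, so $V$ is the curve considered in
\cite{CGY}.

\begin{definition}
  We denote by $M\subset\bar M_{1,0}(X,L)$ the open subspace of stable maps
  $f:E\to X$ with $E$ irreducible. Its universal curve and universal map are
  denoted $\pi:\calC\to M$ and $f:\calC\to X$.
\end{definition}

These maps are birational onto their images and have no automorphisms. They are
the normalizations of the curves of geometric genus one, and the partial
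normalizations of the rational curves that keep one node.

\begin{lemma}\label{boundary}
  At the point corresponding to a rational curve, $V$ is analytically isomorphic
  to the union of the coordinate axes in $\CC^p$. The space $M$ is proper and
  contains $pN_p$ maps with singular source. At each of them $M$ is a smooth
  curve, and $f:\calC\to X$ is a local isomorphism at the node.
\end{lemma}

\begin{proof}
  Let $C\in|L|$ be rational. No nonzero section of $\calO_C(C)=\omega_C$
  vanishes at all $p$ nodes, since $\PP^1$ has no regular differentials. So the
  smoothing parameters of the nodes are local coordinates on $|L|$, and $V$ is
  the union of the coordinate axes. Along each axis we normalize the $p-1$ nodes
  that persist. This gives a family in $M$ whose total space maps isomorphically
  to $X$ near the remaining node. Its central member is unramified with normal
  bundle $\omega_E$, so the tangent space to $M$ there has dimension one.

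  These families supply the limits of all arcs in $M$ whose images tend to a
  rational curve. A stable map whose image has geometric genus one has
  irreducible source by stability. Hence $M$ is proper.
\end{proof}

\begin{lemma}\label{criterion}
  Let $f:E\to X$ be a point of $M$ with $E$ smooth, and let $R$ be the divisor of
  zeros of $df$. If $\deg R\le1$ then $M$ is a smooth curve at $f$. If
  $\deg R=1$, its tangent space is the torsion subsheaf of the normal sheaf $N_f$.
\end{lemma}

\begin{proof}
  The equigeneric locus of the curve $f(E)$ has codimension at most $p-1$ in
  $|L|$, and its members admit a simultaneous normalization after base change
  \cite{DH1}. So $M$ has dimension at least one at $f$. Its tangent space is
  $H^0(N_f)$. The torsion of $N_f$ has length $\deg R$, and the quotient by it is
  $\omega_E(-R)$ because $K_X$ is trivial (compare \cite{AC}). Hence
  $h^0(N_f)=\max(1,\deg R)$.
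\end{proof}

\begin{remark}\label{genus2}
  For $p=2$ the surface $X$ is a double plane branched along a general sextic.
  The curves of genus one lie over its tangent lines, and they have a singular
  branch precisely for the inflectional tangents, where it is an ordinary cusp.
  So propositions \ref{cusp} and \ref{irred} below are clear in this case. We
  assume $p\ge3$ in the next three sections.
\end{remark}


\section{The neighborhood of a nodal fiber}\label{sec-fiber}

Let $X_0\to\PP^1$ be a general elliptic K3 surface with a section $S$. It has
$24$ nodal fibers, and its monodromy group is $SL_2(\ZZ)$. The sum of $S$ and $p$
fibers is a primitive polarization $L_0$ of genus $p$, and all members of $|L_0|$
have this form.

Choose a smooth variety that is \'etale over the moduli stack of polarized K3
surfaces, with a point corresponding to $(X_0,L_0)$. Substitute algebraically
independent elements of $s\,\CC[[s]]$ for local coordinates at this point. This
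gives a family $\calX$ over $\CC[[s]]$ with special fiber $X_0$ whose generic
point dominates the moduli space.

Let $K$ be any complete algebraically closed valued extension of $\CC((s))$. Then
$X_K$ is a base change of the geometric generic polarized K3 surface, and
$\Pic X_K=\ZZ L$. The assertions of propositions \ref{cusp} and \ref{irred} are
constructible conditions on the moduli space, so it suffices to prove them for
$X_K$. Note that all nonzero integers have absolute value $1$ in $K$.

Fix a nodal fiber $F\subset X_0$, and let $\frX$ be the formal completion of
$\calX$ along $F$. The curve $F$ has an \'etale $\ZZ$-cover $\tilde F$, an
infinite chain of smooth rational curves $\Gamma_j$ with $j\in\ZZ$. It extends
uniquely to an \'etale cover $\tilde\frX\to\frX$. Let $\gamma$ be the deck
transformation that takes $\Gamma_j$ to $\Gamma_{j+1}$.

\begin{lemma}\label{normalform}
  There are a function $z$ on $\tilde\frX$ and a power $t=s^e$ with $e\ge1$ that
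  have the following properties.
  \begin{enumerate}
  \item The ring of global functions on $\tilde\frX$ is $A=\CC[[s,z]]$, and $z$
    reduces modulo $s$ to a local coordinate on the base $\PP^1$.
  \item The formal scheme $\tilde\frX$ is glued from charts with coordinates
    $x_j,y_j$ over $A$, for $j\in\ZZ$, subject to
    \[ x_jy_j=z-jt,\qquad x_{j+1}y_j=1. \]
    Here $x_j$ restricts to a coordinate on $\Gamma_j$.
  \item We have $\gamma^*z=z+t$ and $\gamma^*x_{j+1}=u_jx_j$ with $u_j\in A^*$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We have $H^0(\calO_{\tilde F})=\CC$ and $H^1(\calO_{\tilde F})=0$, and $F$ is a
  fiber. Therefore the structure sheaf of $\tilde\frX$ modulo $s$ has no $H^1$,
  and a local coordinate on $\PP^1$ lifts, order by order in $s$, to a function
  $z$ on $\tilde\frX$. This makes $\tilde\frX$ a flat deformation of $\tilde F$
  over $\Spf A$, and (1) follows.

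  The automorphism $\gamma^*$ of $A$ is the identity modulo $s$. Suppose that
  $\gamma^*z-z$ is not a unit times a power of $s$. By Weierstrass preparation it
  then vanishes at $z=z_0$, for some $z_0$ in the maximal ideal of a finite
  extension of $\CC[[s]]$. The fiber over $z_0$ is invariant under $\gamma$, and
  its quotient is a flat formal deformation of $F$ in $\calX$. By Grothendieck's
  existence theorem we obtain a curve of self-intersection zero on $X_K$, which
  is impossible. Hence $\gamma^*z=z+tu$ with $t=s^e$ and $u\in A^*$.

  The $\CC[[s]]$-linear operator $(\gamma^*-1)/t$ on $A$ reduces modulo $s$ to a
  unit times $d/dz$. It is thus surjective modulo $s$, and so it is surjective. A
  preimage of $1$ that vanishes at $z=0$ has invertible derivative. Taking it as
  our new $z$, we achieve $\gamma^*z=z+t$.

  The tangent sheaf of $\tilde F$ has no $H^1$, so a deformation of $\tilde F$ is
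  determined by the deformations of its nodes. Hence $\tilde\frX$ is glued from
  charts $x_jy_j=h_j$ with $h_j\in A$ and $x_{j+1}y_j=1$. As $X_0$ is smooth,
  $h_j$ is a unit times $z-c_j$ for some $c_j\in s\,\CC[[s]]$. The units can be
  absorbed into the coordinates one after the other. Since $\gamma$ shifts the
  nodes we have $c_{j+1}=c_j+t$, and a translation of $z$ gives (2).

  The fiber over $z=it$ consists of two halves, given by $x_i=0$ and by $y_i=0$
  in the $i$-th chart. As $x_{j+1}=x_j/(z-jt)$, the function $x_j$ is meromorphic
  on all of $\tilde\frX$. Its zeros are the first halves for $i\ge j$, and its
  poles are the second halves for $i<j$. So $\gamma^*x_{j+1}$ and $x_j$ have the
  same divisor, and their ratio lies in $A^*$.
\end{proof}

\begin{remark}
  The chain $\tilde F$ is used in \cite{BL} to compute the contributions of
  multiple covers of $F$. To first order, the translation $z\mapsto z+t$ is the
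  gluing map of the twisted ruled surface in \cite{C1}.
\end{remark}

We now pass to analytic spaces over $K$ in the sense of \cite{Be}. The
\emph{tube} of a closed subset of a special fiber is the open set of all points
that reduce into it. Let $U\subset X_K^{an}$ be the tube of $F$, and let
$\tilde U\to U$ be the $\ZZ$-cover given by $\tilde\frX$. On $\tilde U$ we have
$|z|<1$. The functions $x_j$ and $y_j$ are meromorphic, and they are holomorphic
wherever $z\ne it$ for all $i\ne j$.


\section{The ramification of the stable maps}\label{sec-ram}

Let $f:E\to X_K$ be a point of $M$ with $E$ smooth, and let $f_0:E_0\to X_0$ be
its stable reduction. One component of $E_0$ maps isomorphically to $S$, and we
identify it with $S$. We call the connected components of the closure of
$E_0\setminus S$ the \emph{tails}. Each tail maps into a fiber. It is therefore
attached to $S$ at a single node, and different tails lie over different fibers.
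One tail has arithmetic genus one, and the others have genus zero.

The tube $P\subset E^{an}$ of a tail has a single end, namely the outer end
$|v|\to1$ of the annulus at this node, where $v$ reduces to a local coordinate on
$S$. We will use two standard facts on analytic curves (see \cite{BoL}). The
number of zeros of a nonzero analytic function on $P$ is the exponent of the
dominant term of its Laurent series in $v$ near the end. On an annulus, the
dominant exponent increases at each radius by the number of zeros of that
absolute value. We write $a\approx b$ for $|a-b|<|b|$.

\begin{lemma}\label{tails}
  Let $T$ be a tail, with tube $P$.
  \begin{enumerate}
  \item If $T$ lies over a smooth fiber, then $T$ is an unramified cover of this
    fiber, and $f$ is unramified on $P$.
  \item If $T$ lies over the nodal fiber $F$ and $P\to U$ lifts to $\tilde U$,
    then $T$ has genus zero, and $f$ is unramified on $P$.
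  \end{enumerate}
\end{lemma}

\begin{proof}
  (1): Suppose that $T$ is contracted. Then it has genus one by stability. But
  the limit of $f(E)$ is the reduced curve $S$ near the point $f_0(T)$, so the
  tube of this point in $f(E)$ is a disc. As $f$ is the normalization, $P$ is a
  disc too, a contradiction. So $T$ contains an unramified cover of the fiber,
  and by stability nothing else. Then $f_0$ is unramified along $T$, including at
  the node, and the claim follows.

  (2): The function $z$ on $P$ reduces to a local coordinate on $S$. So for every
  $a\in K$ with $|a|<1$ the dominant exponent of $z-a$ at the end is $1$, and
  $z-a$ has exactly one zero. Hence $z$ is an isomorphism of $P$ with the open
  unit disc.
\end{proof}

The map $f$ is unramified outside the tubes of the tails, and a tail without a
cycle lifts to $\tilde F$. So $f$ can only ramify on the tube $P$ of a tail whose
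cycle winds $n\ge1$ times around a nodal fiber $F$. For the rest of this section
we assume that there is such a tail.

Then $E=K^*/q^\ZZ$ is a Tate curve, and the complement of $P$ is a closed disc
disjoint from its skeleton. We choose the coordinate $w$ on $K^*$ so that this
disc is $D=\{|w-1|\le r\}$, with $r<1$. The map $f$ lifts to
\[ \tilde f:K^*\setminus q^\ZZ D\to\tilde U,\qquad
   \tilde f(qw)=\gamma^n\tilde f(w), \]
after replacing $w$ by $1/w$ if necessary. We fix the lift by requiring that the
end at $D$ reduces to a point of $\Gamma_0$. From now on $z$, $x_j$ and $y_j$ are
regarded as functions of $w$. We set
\[ \calA=\{|q|<|w|<1\}\qquad\text{and}\qquad\theta=w\,\frac d{dw}. \]

\begin{lemma}\label{zeta}
  We have $r=|t|$, and there is a constant $c\in K$ with $|c|<1$ such that the
  following holds.
  \begin{enumerate}
  \item On $\calA$ we have
    \[ z=c+\sum_{m>0}\big(b_mw^m-b'_m(q/w)^m\big)
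       \qquad\text{with }b_m\approx b'_m\approx nt. \]
  \item On $\{|w|=1\}\setminus D$ we have $z-c\approx nt\,w/(1-w)$.
  \item The differential $dz$ has exactly two zeros on $P$. They are simple, and
    they are the points $w_0\in\calA$ with $\theta z(w_0)=0$. They satisfy
    $w_0^2\approx-q$ and $|\theta^3z(w_0)|<|\theta^2z(w_0)|$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $h(w)=\sum_{l>0}h_l(w-1)^{-l}$ be the principal part of $z$ at $D$. As $z$
  reduces to a local coordinate on $S$, we have $|h_l|\le r^l$ and $|h_1|=r$. The
  series
  \[ Z(w)=\sum_{i\ge0}\big(h(q^iw)-h(0)\big)+\sum_{i<0}h(q^iw) \]
  satisfies $Z(qw)=Z(w)+h(0)$, while $z(qw)=z(w)+nt$. So $z-Z$ is analytic on
  $K^*$ and changes by a constant under $w\mapsto qw$. Comparing Laurent
  coefficients, we see that it is a constant $c$ and that $h(0)=nt$. As
  $h(0)\approx-h_1$, we get $r=|t|$.

  All Taylor coefficients of $h$ at $0$ are $\approx-h_1$, and all coefficients
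  of $h$ as a series in the positive powers of $1/w$ are $\approx h_1$. This
  gives (1) and (2), and $|z|<1$ gives $|c|<1$.

  The function $\theta z$ descends to $P$ and has dominant exponent $2$ at the
  end, so it has two zeros. By (1) its dominant terms on $\calA$ are
  $b_1w+b_1'q/w$. Hence both zeros lie in $\calA$, one in each of the two classes
  with $w_0^2\approx-q$. There $\theta^2z\approx2nt\,w_0$, whereas
  $\theta^3z=\theta^3z-\theta z$ only involves the smaller terms with $m\ge2$.
\end{proof}

Put $\mu=\max(|c|,|t|)<1$. There is at most one integer $j$ with $|c-jt|<|t|$. If
it exists we call $f$ \emph{resonant}, and otherwise we put $j=0$. As
$|z-c|<|t|$ on $\calA$, the functions $x=x_j$ and $y=y_j$ are holomorphic there.

\begin{lemma}\label{cases}
  One of the following two cases occurs.
  \begin{enumerate}
  \item[(A)] One of the functions $x,y$ has no zero on $\calA$. Its dominant
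    exponent is $k$ (for $x$) or $-k$ (for $y$), where $k\ge1$ and $|q|^k=\mu^n$.
  \item[(B)] The map $f$ is resonant, and $x$ and $y$ have one simple zero each
    on $\calA$, say $\alpha$ and $\beta$. The dominant exponents of $x$ are $k$
    and $k+1$, where $k\ge0$ and $|q|^k|\alpha|=|t|^n$. Moreover
    $|\alpha\beta|=|q|$, and if $|\beta|>|\alpha|$ then $|c-jt|=|t\beta|$.
  \end{enumerate}
  If $f$ is not resonant then neither $x$ nor $y$ has a zero on $\calA$. If
  $|q|<|t|^n$ then we are in case (B) with $k=0$.
\end{lemma}

\begin{proof}
  By lemma \ref{normalform} we have
  \begin{equation}\label{closing}
    x(qw)=u(z(w))\cdot x(w)\cdot\prod_{i=j-n}^{j-1}\big(z(w)-it\big)
  \end{equation}
  for some $u\in A^*$. Let $\|\cdot\|_\rho$ denote the Gauss norm at radius
  $\rho$. Lemma \ref{zeta} shows that $\|z-it\|_1=\|z-it\|_{|q|}=\mu$ for all $i$.
  Hence
  \[ \|x\|_{|q|}=\mu^n\,\|x\|_1\qquad\text{and}\qquad
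     \|y\|_{|q|}=\mu^{-n}\,\|y\|_1. \]
  By lemma \ref{zeta} (1) the product $xy=z-jt$ has no zero on $\calA$ if $f$ is
  not resonant, and two zeros otherwise. If one of the factors has no zero, the
  relation between the norms gives (A). Otherwise it gives
  $|q|^k|\alpha|=|t|^n$, which forces $k\ge0$ because $|\alpha|>|q|$. The other
  assertions in (B) are read off from the Newton polygon of $z-jt$. Finally, in
  both cases $k\ge1$ implies $|q|\ge|q|^k\ge|t|^n$.
\end{proof}

\begin{proposition}\label{cusp}
  On a general K3 surface, a curve of geometric genus one in $|L|$ has at most
  one singular branch, and such a branch is an ordinary cusp.
\end{proposition}

\begin{proof}
  A ramification point of $f$ is one of the two points $w_0$ of lemma \ref{zeta}
  (3), and both $\theta x$ and $\theta y$ vanish there. In case (A) this cannot
  happen, since $\theta x\approx kx$ or $\theta y\approx-ky$ on $\calA$.

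  In case (B) write $x=\sum d_iw^i$. Suppose that $k=0$. Letting the radius tend
  to $1$ and to $|q|$, we get $|d_i|\le|d_1|$ for $i>0$ and $|d_iq^i|\le|d_0|$ for
  $i<0$. Moreover $|d_0|=|\alpha d_1|<|d_1|$. It follows that
  $\theta x\approx d_1w$ for $|w|=|q|^{1/2}$, so again $f$ is unramified.

  Now let $k\ge1$. Then $\theta x$ has the same dominant exponents as $x$, so it
  has only one zero on $\calA$, of absolute value $|\alpha|$. Hence there is at
  most one ramification point $w_0$. At this point the terms with $i=k$ and
  $i=k+1$ are larger than all others. With $d'=(k+1)d_{k+1}w_0^{k+1}$, the
  equation $\theta x(w_0)=0$ gives
  \[ \theta^2x(w_0)\approx d'\qquad\text{and}\qquad
     \theta^3x(w_0)\approx(2k+1)\,d'. \]
  These have the same absolute value. By lemma \ref{zeta} (3) the second and
  third derivatives of $(x,z)$ at $w_0$ are therefore linearly independent. So
  the branch is an ordinary cusp.
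\end{proof}

Together with lemmas \ref{boundary} and \ref{criterion} this gives:

\begin{corollary}\label{smooth}
  The space $M$ is a smooth projective curve. It is the normalization of $V$.
\end{corollary}


\section{The components of $M$}\label{sec-comp}

In this section $K$ is the completion of the algebraic closure of $\CC((s))$. We
apply section \ref{sec-ram} to a point $\xi\in M^{an}$ by passing to the completed
algebraic closure of its residue field.

Let $B$ be a component of $M$. Let $\calB$ be the normalization of the closure of
its image in the relative linear system over the valuation ring of $K$. We call
the irreducible components of the special fiber $\calB_0$ the \emph{sheets} of
$B$. Each sheet maps onto a curve in $|L_0|$, so its generic member contains a
moving fiber $F_b$. By lemma \ref{tails} (1) the stable reduction there consists of
$S$, of rational tails over nodal fibers, and of an isogeny onto $F_b$.

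The degree $N$ of this isogeny will be called the \emph{index} of the sheet. The
isogeny corresponds to a sublattice $\Lambda\subset H_1(F_b,\ZZ)$ of index $N$, and
we call the sheet \emph{cyclic} if the quotient is a cyclic group. The sheet
dominates a component of the curve of all pairs $(b,\Lambda)$. As $SL_2(\ZZ)$ acts
transitively on the sublattices with quotient $\ZZ/N$, the cyclic pairs of index
$N$ form a single component.

Consider a branch of a sheet along which $F_b$ tends to a nodal fiber $F$, with
vanishing cycle $\delta$. Its \emph{type} is the pair $(k,n)$ with
$\Lambda\cap\ZZ\delta=k\ZZ\delta$ and $kn=N$. Along the branch the isogeny is the
map of Tate curves $w\mapsto w^k$, and the Tate parameters $q_0$ of the source and
$b$ of the target satisfy $q_0^k=b^n$. In the limit the cycle of the source winds
$n$ times around $F$. If $k=1$ or $n=1$ then the sheet is cyclic. Conversely, a
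cyclic sheet has a branch with $n=1$ over every nodal fiber.

Fix such a branch, of arbitrary type $(k,n)$, centered at a point $o\in\calB_0$.
Let $C_o\in|L_0|$ be the corresponding divisor, which is supported on $S$ and the
nodal fibers. The tube $\Omega\subset B^{an}$ of $o$ is connected, and its ends
correspond to the branches of $\calB_0$ at $o$ \cite{BoL}. Let $\zeta$ be the Gauss
point of the disc of radius $|t|$ around the origin.

\begin{lemma}\label{family}
  The stable reduction of every point of $\Omega$ has a cycle that winds $n$ times
  around $F$. The quantities $q$ and $c$ of section \ref{sec-ram} define finite
  surjective analytic maps from $\Omega$ to the open unit disc. If $c(\xi)=\zeta$
  and $|q(\xi)|^{k'}=|t|^n$, then $\calB_0$ has a branch of type $(k',n)$ at $o$.
\end{lemma}

\begin{proof}
  Extend $\tilde F\to F$ to a $\ZZ$-cover of the support of $C_o$ that is trivial
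  over the other components. The monodromy of its pull-back is locally constant
  on the space of stable maps with image $C_o$, because the fundamental group of a
  nodal curve is a quotient of that of any nearby curve. The tubes of the
  resulting closed subsets are open, and $\Omega$ is connected. This proves the
  first statement. In particular, along all branches at $o$ the moving fiber tends
  to $F$, with the same $n$.

  Lift a transversal to $S$ at a general point to an analytic disc in $X_K^{an}$.
  Every curve in $\Omega$ meets this disc exactly once, and we use the intersection
  point as the origin $w=1$. The family over $\Omega$ is then a pull-back of the
  Tate curve by an analytic function $q$, with the sign ambiguity in $w^{\pm1}$
  removed by $n>0$. The normalized lift $\tilde f$ depends analytically on the
  point of $\Omega$, as $\tilde U\to U$ is a covering. So the Laurent coefficient
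  $c$ is analytic where $q\ne0$. Being bounded, it extends to $\Omega$.

  On the end that belongs to a branch of type $(k',n)$, the function $q$ reduces to
  $q_0$. The $2$-torsion point $w=\sqrt q$ reduces to a point of the tail over
  $F_b$, and the value of $z$ at this point differs from $c$ by less than $|t|$. So
  $c$ reduces to a unit times $b$. Hence $|q|^{k'}=|c|^n$ far out on this end, and
  both sides tend to $1$. It follows that $q$ and $c$ are proper and nonconstant,
  hence finite and surjective.

  Finally, lift the segment from $\zeta$ to the boundary of the unit disc to a
  path in $\Omega$ that starts at $\xi$. It tends to an end. None of its points is
  resonant, so by lemma \ref{cases} the continuous function $n\log|c|/\log|q|$
  takes integer values on it. This function is therefore constant.
\end{proof}

\begin{lemma}\label{down}
  Every component $B$ has a cyclic sheet.
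\end{lemma}

\begin{proof}
  Start with any branch as above. By lemma \ref{family} the function $q$ has a zero
  in $\Omega$. Join it to an end by an arc, and let $\xi$ be the first point of the
  arc with $|q|=|t|^n$. Between the zero and $\xi$ we are in case (B) of lemma
  \ref{cases} with $k=0$, and the integer $j$ is constant by continuity. There
  $|\alpha|=|t|^n$, so $|\beta|=|q|/|t|^n$ tends to $1$ as we approach $\xi$. Hence
  $|c-jt|$ tends to $|t|$ from below. This means that $c(\xi)$ is the boundary point
  $\zeta$ of the open disc $\{|c-jt|<|t|\}$. By lemma \ref{family} there is a branch
  of type $(1,n)$.
\end{proof}

\begin{lemma}\label{up}
  Suppose that $n=1$, and let $d$ be the multiplicity of $F$ in $C_o$. Then
  $\calB_0$ has a branch of type $(d,1)$ at $o$.
\end{lemma}

\begin{proof}
  The set $\Omega_t=\{|c|\le|t|\}\subset\Omega$ is an affinoid, finite over a closed
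  disc. So $|q|$ attains its maximum on $\Omega_t$ at a point $\xi$ over $\zeta$.
  This point is not resonant, and $|q(\xi)|^k=|t|$ for some $k\ge1$. By lemma
  \ref{family} it suffices to show that $k=d$.

  We work with the map corresponding to $\xi$. The reduction $\bar c$ of $c/t$ is
  transcendental over $\CC$. By lemma \ref{zeta} (2), the reduction of $z/t$ at
  radius $1$ is
  \[ \bar z=\bar c+\frac{\bar w}{1-\bar w}, \]
  and $|z|>|t|$ on the annulus $r<|w-1|<1$. So $x_0$ has no zeros or poles on this
  annulus. By our choice of the lift it reduces to a nonzero constant near $D$, and
  hence on the whole annulus. Thus $\|x_0\|_1=1$, and the reduction $\bar x_0$ is a
  rational function of $\bar w$ that has order zero at $\bar w=1$.

  The dominant exponent of $x_0$ is $k$ on $\calA$, and by (\ref{closing}) also on
  $q^{-1}\calA$. So $\bar x_0$ has a zero of order $k$ at $0$ and a pole of order $k$
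  at $\infty$. Its other zeros and poles lie at integer values of $\bar z$.
  Therefore
  \[ \bar x_0=a\,\bar w^k\prod_{i\in\ZZ}(\bar z-i)^{m_i}
     \qquad\text{with }\sum_im_i=0, \]
  where $a\ne0$ and almost all $m_i$ vanish. The dominant coefficients of $x_0$ on
  $\calA$ and on $q^{-1}\calA$ thus reduce to $a\prod(\bar c-i)^{m_i}$ and
  $a\prod(\bar c-1-i)^{m_i}$, respectively. On $q^{-1}\calA$ we have $z+t\approx c$.
  Comparing dominant terms in (\ref{closing}), we find that $q^k/t$ reduces to a
  nonzero complex multiple of
  \[ \prod_i(\bar c-i)^{l_i},\qquad\text{where } l_i=\delta_{i,0}+m_{i-1}-m_i. \]

  By the choice of $\xi$ the function $q^k/t$ is bounded by $1$ on $\Omega_t$. So it
  is integral over the ring of functions bounded by $1$ on the disc $|c|\le|t|$
  \cite[section 6.3]{BGR}, and its reduction is integral over $\CC[\bar c]$. Hence
  all $l_i$ are non-negative. But $\sum l_i=1$ and $\sum i\,l_i=\sum m_i=0$. It
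  follows that $l_i=\delta_{i,0}$, and so all $m_i$ are zero.

  Now $d$ is the sum of the degrees over $F$ of the components of the tail. The
  non-contracted components correspond to the points of the fundamental domain
  $\calA\cup(\{|w|=1\}\setminus D)$ at which some $x_j$ has absolute value $1$ and
  nonconstant reduction. On $\calA$ there is no such point, since $|t|<|x_0|<1$ and
  $|x_j|=|x_0|\,|t|^{-j}$. On the remaining part $|x_0|=1$, so that $|x_j|\ne1$ for
  $j\ne0$, and $x_0$ has constant reduction on every residue class. Only the Gauss
  point of radius $1$ is left. There $\bar x_0=a\,\bar w^k$ has degree $k$, so $d=k$.
\end{proof}

\begin{proposition}\label{irred}
  For a general K3 surface the curves $M$ and $V$ are irreducible.
\end{proposition}

\begin{proof}
  Let $B$ be a component of $M$. By lemma \ref{down} we can choose a cyclic sheet of
  $B$ of maximal index $N$. If $N<p$, its generic member contains a nodal fiber $F$.
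  Choose a branch over $F$ with $n=1$. Then $F$ has multiplicity $d>N$ in $C_o$, and
  lemma \ref{up} yields a cyclic sheet of index $d$, a contradiction. So $N=p$.

  Thus the closure of every component $B$ in the relative space of stable maps
  contains the same irreducible curve, namely the curve of maps $S\cup E\to X_0$
  with $E\to F_b$ a cyclic isogeny of degree $p$. Such a map is unramified, so its
  normal bundle is the dualizing sheaf of the source, and $\bar M_{1,0}(X_0,L_0)$ is
  a smooth curve there. Over a finite extension of $\CC[[s]]$ over which all
  components are defined, the local ring of the relative space at this point has
  dimension two and embedding dimension two. So it is a domain, and there is only
  one component.
\end{proof}


\section{Computation of the genus}\label{sec-genus}

We return to a general complex K3 surface. Let $g_p$ be the genus of $M$, and let
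$k_p$ be the number of ramified maps in $M$. By lemma \ref{boundary} and corollary
\ref{smooth}, $\calC$ is a smooth surface, fibered over $M$ with $pN_p$ irreducible
nodal fibers. Hence the relative dualizing sheaf is $\omega=\pi^*\lambda$ for a line
bundle $\lambda$ of degree $pN_p/12$. The map $f:\calC\to X$ has degree $e_p$.

We will count the zeros of two sections. The first is the derivative of $f$ along
the fibers of $\pi$, which is a section $\tau$ of the rank two bundle
$f^*T_X\otimes\omega$. The second is the pull-back of the holomorphic $2$-form of
$X$. It is a section of $K_\calC=\pi^*(\lambda\otimes K_M)$, and so it comes from a
nonzero section $J$ of $\lambda\otimes K_M$.

\begin{lemma}\label{local}
  \begin{enumerate}
  \item The zeros of $\tau$ are the nodes of the fibers of $\pi$ and the
    ramification points of the maps. All of them are simple.
  \item The zeros of $J$ are the ramified maps. All of them are simple.
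  \item The curve $V$ has an ordinary cusp at each of the $k_p$ corresponding
    points. Its only other singular points are those of lemma \ref{boundary}.
  \end{enumerate}
\end{lemma}

\begin{proof}
  At the node of a fiber, with local equation $v_1v_2=\epsilon$, the sheaf
  $\omega^\vee$ is generated by $v_1\partial_{v_1}-v_2\partial_{v_2}$. As $f$ is a
  local isomorphism there, $\tau$ has a simple zero and $J$ does not vanish. At an
  unramified map with smooth source, a nonzero tangent vector to $M$ is a nowhere
  vanishing normal vector field. So $J$ does not vanish, and $M\to|L|$ is an
  immersion. This map is also injective on the maps with smooth source.

  It remains to consider a ramified map. Let $\epsilon$ be a local coordinate on $M$.
  By proposition \ref{cusp} and the Morse lemma there are coordinates $(v,\epsilon)$
  on $\calC$ and $(x,y)$ on $X$ in which $f$ is given by
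  \[ x=v^2+a(\epsilon),\qquad y=y(v,\epsilon),\qquad y(v,0)=v^3. \]
  By lemma \ref{criterion} the vector $(a'(0),y_\epsilon(v,0))$ is a nonzero torsion
  element modulo $(2v,3v^2)$. So $a'(0)\ne0$ and $y_\epsilon(v,0)=\frac32a'(0)\,v$.
  Thus $y_v(0,\epsilon)$ vanishes to order one. Since $\tau=(2v,y_v)$, and since the
  Jacobian of $f$ at $v=0$ is $-a'(\epsilon)\,y_v(0,\epsilon)$, this proves (1) and
  (2).

  The map $M\to|L|$ has derivative zero at this point, because the tangent vector
  is torsion. On the other hand, $|L|$ maps locally to the base of the versal
  deformation of the cuspidal branch when this branch is the only one through its
  center; in general we argue as follows. The function $H_{(x,y)}$ on $|L|$ that
  evaluates a local equation of a curve at a point $(x,y)$ is affine linear. Along
  $M$ it is the product of an equation $G(x,y,\epsilon)$ of the deformed cuspidal
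  branch and an equation $G'(x,y,\epsilon)$ of the other branches. Eliminating $v$
  gives
  \[ G=y^2-x^3+\epsilon^2G_2+\epsilon^3G_3+\cdots, \]
  and $G'=G'_0+O(\epsilon^2)$, after normalizing both equations by units. We have to
  show that the coefficients of $\epsilon^2$ and $\epsilon^3$ in $GG'$ are linearly
  independent modulo $(y^2-x^3)G_0'$. Restricted to the cuspidal branch they are
  $G'_0G_2$ and $G'_0G_3$, so it suffices to show that $G_2$ and $G_3$ are
  independent there.

  We may take $a(\epsilon)=\epsilon$. Write
  $y(v,\epsilon)=y^+(x,\epsilon)+v\,y^-(x,\epsilon)$ with $v^2=x-\epsilon$. Then
  $y^+=O(\epsilon^2)$ and $y^-=x+\frac12\epsilon+O(\epsilon^2)$, and we can take
  $G=(y-y^+)^2-(x-\epsilon)(y^-)^2$. At the origin $G_2=0$ and $G_3=\frac14$. So
  they are independent unless $G_2$ vanishes on the branch. Now $J$ has a simple
  zero, so at a general point of the branch the normal displacement of the curve
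  has order exactly two in $\epsilon$. Hence $G_2$ does not vanish on the branch.
  The local ring of $V$ therefore contains elements of orders $2$ and $3$ in
  $\epsilon$ and none of order $1$, which proves (3).
\end{proof}

\begin{theorem}\label{main}
  Let $(X,L)$ be a general primitively polarized K3 surface of genus $p\ge2$. Its
  Severi curve is irreducible. The number of cuspidal curves of geometric genus one
  in $|L|$, and the geometric and arithmetic genus of the Severi curve, are
  \[ k_p=24e_p-pN_p,\qquad g_p=1+12e_p-\frac{13}{24}\,pN_p,\qquad
     a_p=g_p+k_p+(p-1)N_p. \]
\end{theorem}

\begin{proof}
  Irreducibility is proposition \ref{irred}. As $c_1(T_X)=0$ and $\omega^2=0$, we
  have $c_2(f^*T_X\otimes\omega)=24e_p$. So lemma \ref{local} (1) gives
  $24e_p=k_p+pN_p$. Lemma \ref{local} (2) gives $k_p=pN_p/12+2g_p-2$. Finally, the
  $\delta$-invariant is $1$ for an ordinary cusp and $p-1$ for the coordinate axes
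  in $\CC^p$.
\end{proof}

Taking the logarithmic derivative of the first series in (\ref{gyz}) gives
$pN_p=24\sum_n\sigma(n)N_{p-n}$. Hence
\[ k_p=24\sum_{n=1}^p(n-1)\,\sigma(n)\,N_{p-n}\qquad\text{and}\qquad
   g_p=1+\sum_{n=1}^p(12n-13)\,\sigma(n)\,N_{p-n}, \]
and the second identity is the generating series stated in the introduction.

\begin{remark}
  For small $p$ we obtain the following numbers.
  \[ \begin{array}{|c|c|c|c|c|c|}\hline
       p   & 2   & 3    & 4      & 5       & 6       \\ \hline
       N_p & 324 & 3200 & 25650  & 176256  & 1073720 \\ \hline
       e_p & 30  & 480  & 5460   & 49440   & 378420  \\ \hline
       k_p & 72  & 1920 & 28440  & 305280  & 2639760 \\ \hline
       g_p & 10  & 561  & 9946   & 115921  & 1051451 \\ \hline
       a_p & 406 & 8881 & 115336 & 1126225 & 9059811 \\ \hline
     \end{array} \]
  The first column agrees with the Pl\"ucker formulas: the dual of a general sextic
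  is a plane curve of degree $30$ with $324$ nodes and $72$ cusps. The number
  $k_3=1920$ agrees with Salmon's formula for surfaces in $\PP^3$ \cite{S}.
\end{remark}

\begin{corollary}
  As $p\to\infty$ we have $g_p\sim(2\sqrt2\,\pi)^{-1}p^{-21/4}e^{4\pi\sqrt p}$ and
  $a_p\sim3g_p$.
\end{corollary}

\begin{proof}
  Put $q=e^{-h}$ in (\ref{gyz}). As $h\to0$ the first series is asymptotic to
  $(h/2\pi)^{12}e^{4\pi^2/h}$, and $\sum n\,\sigma(n)q^n\sim\pi^2/(3h^3)$. Both
  series in (\ref{gyz}) have increasing coefficients. So Ingham's Tauberian theorem
  \cite{I} gives
  \[ N_p\sim\frac{e^{4\pi\sqrt p}}{\sqrt2\,p^{27/4}}\qquad\text{and}\qquad
     e_p\sim\frac{p^{3/2}}{24\pi}\,N_p. \]
  In particular $pN_p=o(e_p)$, and theorem \ref{main} yields $g_p\sim12e_p$ and
  $a_p\sim36e_p$.
\end{proof}


\end{document}
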